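\documentclass{article}

\usepackage{amsthm,amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Nice formulas of every avoidability index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A formula is nice if each of its variables is repeated within some fragment.
Ochem and Rosenfeld proved that nice formulas with at most three variables are $3$-avoidable,
and conjectured that the same holds for any number of variables.
We determine the possible avoidability indices of nice formulas: every integer $k\ge2$ occurs.
This disproves the conjecture.
It also shows that there are avoidable patterns of arbitrarily large index, whereas the largest index known so far was $5$.
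In the other direction, every nice formula with $n$ variables is avoidable over $2\log_2\log_2 n+O(1)$ letters.
\end{abstract}

\section{Introduction}\label{sec:intro}

We write $\Sigma_k=\{0,1,\ldots,k-1\}$, and $\Sigma_k^n$ for the set of words of length $n$ over $\Sigma_k$.
A \emph{formula} $f$ is a finite set of non-empty words, its \emph{fragments}, whose letters are called \emph{variables}.
It is usually written by listing the fragments with dots between them.
A morphism $h$ that maps every variable to a non-empty word is an \emph{occurrence} of $f$ in a word $w$
if $h(\phi)$ is a factor of $w$ for every fragment $\phi$.
If there is no such morphism, then $w$ \emph{avoids} $f$.
The formula is \emph{$k$-avoidable} if some infinite word over $\Sigma_k$ avoids it, and \emph{avoidable} if this holds for some $k$.
The least such $k$ is the \emph{avoidability index} $\lambda(f)$, or simply the index of $f$.

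A \emph{pattern} is a formula with a single fragment.
Replacing each dot of a formula by a new variable gives a pattern with the same index~\cite{Cassaigne}.
So patterns and formulas have the same set of indices.

Avoidable patterns were characterized by Bean, Ehrenfeucht, and McNulty~\cite{BEM} and by Zimin~\cite{Zimin}.
Much less is known about their indices.
Thue~\cite{Thue} showed that $\lambda(AAA)=2$ and $\lambda(AA)=3$.
Baker, McNulty, and Taylor~\cite{BMT} found a pattern of index $4$, and Clark~\cite{Clark} found patterns of index $5$.
To our knowledge, no avoidable pattern of larger index was known, and whether the index is bounded has been a long-standing question,
see~\cite{Currie93,Currie13} and~\cite[Section~4]{circular}.
For an avoidable pattern with $n$ variables, a method of Mel'nichuk gives the upper bound $2(n+2)$, see~\cite{McNulty}.

A formula is \emph{nice} if each variable appears at least twice in one of the fragments, which may depend on the variable.
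The nice patterns are the doubled patterns, and Ochem~\cite{Ochem} proved that they are $3$-avoidable.
Building on the work of Gamard, Ochem, Richomme, and S\'e\'ebold~\cite{circular}, Ochem and Rosenfeld obtained the following.

\begin{theorem}[\cite{ternary}]\label{thm:ternary}
If $f$ is nice and has at most three variables, then $\lambda(f)\le3$.
\end{theorem}

They raise in~\cite{ternary} the question of removing the restriction on the number of variables.
In~\cite{nice}, they prove that all nice formulas are avoidable and conjecture that all of them are $3$-avoidable.

This paper settles the case of an arbitrary number of variables.
In Section~\ref{sec:large}, we construct for every $k$ a nice formula that is not $k$-avoidable.
So the conjecture is false, and the index of avoidable patterns is unbounded.
In Section~\ref{sec:exact}, we deduce our main result, Theorem~\ref{thm:exact}: every integer $k\ge2$ is the index of a nice formula.
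In Section~\ref{sec:upper}, we give a positive counterpart of Theorem~\ref{thm:ternary} for all nice formulas.
With $n$ variables, the index is at most $2\log_2\log_2n+O(1)$, where the earlier bounds that we know of are at least linear in $n$.
None of the proofs uses a computer.

\section{Nice formulas with large index}\label{sec:large}

\begin{theorem}\label{thm:large}
For every $k\ge2$, there exists a nice formula $f$ such that $\lambda(f)>k$.
\end{theorem}

Our formula has one fragment $XY_1\cdots Y_mX$ for each variable $X$.
To find an occurrence in a given word, we need a set of factors such that every member $x$ appears in a factor $xvx$,
where $v$ can be cut into a prescribed number of members of the set.
We use short factors, and also factors that come back at one of many fixed scales.
The gap after a factor of the second kind is cut into short factors.
The gap after a short factor can be too long for that, and we cut it using long factors of the second kind.
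The point is that a frequent factor comes back at almost every scale.

We fix $k\ge2$ and set
\[
\rho=2k+1,\qquad q=k+k^2+\cdots+k^\rho,\qquad K=3^q,\qquad \ell=8K(\rho+1),
\]
\[
t=2\ell k^{\ell+1},\qquad m_i=2^i\ell\quad(1\le i\le t+2),\qquad N=m_{t+2},\qquad S=(\rho+1)tN.
\]
Let $u$ be a finite word over $\Sigma_k$ and let $x$ be a non-empty factor of $u$.
\begin{itemize}
 \item We say that $x$ has \emph{type $0$ in $u$} if $|x|\le\rho$.
 \item For $1\le i\le t$, we say that $x$ has \emph{type $i$ in $u$} if $u$ has a factor $xvx$ with $m_i\le|v|\le\rho m_i$.
\end{itemize}
A factor may have several types, or none.
Let $T=\tau_1\cdots\tau_m$ be a word over $\{0,1,\ldots,t\}$.
A factor $v$ of $u$ \emph{matches $T$ in $u$} if $v=y_1\cdots y_m$, where each $y_j$ has type $\tau_j$ in $u$.
Types and matches in $u$ remain valid in every word that contains $u$. Also,
\begin{equation}\label{eq:zero}
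\text{a factor $v$ matches $0^m$ if and only if $m\le|v|\le\rho m$.}
\end{equation}

For $1\le i\le t$, the \emph{block} $B_i=0^{m_i}i^{m_i}$ consists of $m_i$ letters $0$ followed by $m_i$ letters $i$. We define
\[
T_0=B_1^{N/m_1}B_2^{N/m_2}\cdots B_t^{N/m_t}\,0^S
\qquad\text{and}\qquad
T_i=0^{m_i}\quad(1\le i\le t).
\]
In~\eqref{eq:zero}, the length of $v$ can vary by a factor $\rho$. The next lemma achieves the much larger factor $K$.

\begin{lemma}\label{lem:cut}
Every word $u$ over $\Sigma_k$ such that $2S\le|u|\le2KS$ matches $T_0$ in $u$.
\end{lemma}

\begin{proof}
All types in this proof are types in $u$.
We read $u$ from left to right and make one step for each block of $T_0$.
The step for a block $B_i$ removes a prefix matching $B_i$ from the unread part of $u$. There are two kinds of steps.

\medskip\noindent\emph{Short steps.}
Suppose that at least $(\rho+1)m_i=(2k+2)m_i$ letters are unread.
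Write the next $(2k+2)m_i$ letters as $a_0b_0a_1b_1\cdots a_kb_k$, where all the $a_j$ and $b_j$ have length $m_i$.
Suppose that each $b_j$ contains a letter that does not have type $i$.
Two of these $k+1$ letters are equal, and the number of letters between them is at least $m_i$ and at most $\rho m_i$.
So this letter has type $i$, a contradiction.
Hence, for some $j$, all the letters of $b_j$ have type $i$.
The word $a_0b_0\cdots a_j$ has length $(2j+1)m_i$, so it matches $0^{m_i}$ by~\eqref{eq:zero}, and $b_j$ matches $i^{m_i}$.
A short step removes $a_0b_0\cdots a_jb_j$. It uses between $2m_i$ and $(\rho+1)m_i$ letters.

\medskip\noindent\emph{Long steps.}
Suppose that at least $(\ell+1)m_i$ letters are unread.
Write the next $(\ell+1)m_i$ letters as $ax_1\cdots x_{m_i}$, where $|a|=m_i$ and each $x_j$ has length $\ell$.
If every $x_j$ has type $i$, then this word matches $B_i$, and a long step removes it.
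Otherwise, we say that the long step \emph{fails}.

\medskip
We make a long step whenever at least $3S$ letters are unread and the long step does not fail. In all other cases, we make a short step.
A long step uses at most $(\ell+1)m_t\le S$ letters, so it leaves at least $2S$ unread letters.
The short steps together use at most $\sum_{i=1}^t\frac{N}{m_i}(\rho+1)m_i=S$ letters.
Since $|u|\ge2S$, at least $S$ letters are unread at every moment.
As $S\ge(\rho+1)m_t$, the process goes through all the blocks.
If fewer than $3S$ letters are unread at the end, then they match $0^S$ by~\eqref{eq:zero} and we are done.

So we assume that at least $3S$ letters are unread at the end. Then every short step is due to a failure.
We call \emph{phase $i$} the sequence of the $N/m_i$ steps for the blocks $B_i$.
A phase is \emph{slow} if at least half of its steps are short.
We will show that at most $t/2$ phases are slow.

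Let phase $i$ be slow.
Consider a short step of this phase, made after $p$ letters have been read.
The failure gives a \emph{witness}, that is, a position in the interval $(p,p+(\ell+1)m_i]$
at which there starts a factor of length $\ell$ that does not have type $i$.
We keep one witness for each of the short steps number $1,\ell+1,2\ell+1,\ldots$ of the phase.
This gives at least $N/(2\ell m_i)$ witnesses.
Every step of the phase uses at least $2m_i$ letters, so any two of these witnesses are at distance at least $2\ell m_i-(\ell+1)m_i\ge m_i$.
Every step of the phase uses at most $(\ell+1)m_i$ letters, so they all lie in an interval of $(\ell+1)N$ consecutive integers.
By the pigeonhole principle, there are a word $z_i\in\Sigma_k^\ell$ that does not have type $i$
and a set $P$ of these witnesses such that $z_i$ starts at every position of $P$ and
\begin{equation}\label{eq:many}
|P|\ge\frac{N}{2\ell k^\ell m_i}.
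\end{equation}

Let $\beta$ be the number of integers $j$ with $i\le j\le t$ such that $z_i$ does not have type~$j$.
For $i\le j\le t+2$, let $\varphi(j)$ be the largest number of elements of $P$ in an interval of $m_j$ consecutive integers.
Then $\varphi(i)=1$, and $\varphi(j+1)\le2\varphi(j)$ for $i\le j\le t+1$.
Suppose that $i\le j\le t$ and that $z_i$ does not have type $j$.
Two elements of $P$ at distance $d$ with $2m_j\le d<4m_j$ would give a factor $z_ivz_i$ with $m_j\le|v|=d-\ell\le\rho m_j$.
So there are no such elements.
It follows that the elements of $P$ in an interval of $4m_j=m_{j+2}$ integers lie in an interval of $2m_j=m_{j+1}$ integers.
That is, $\varphi(j+2)\le\varphi(j+1)$.
Therefore $\varphi(t+2)\le2^{t+2-i-\beta}=2^{-\beta}N/m_i$, and
\begin{equation}\label{eq:few}
|P|\le(\ell+1)\varphi(t+2)\le\frac{(\ell+1)N}{2^\beta m_i}.
\end{equation}
Since $\ell\ge7$, we have $2\ell(\ell+1)\le2^\ell$. So~\eqref{eq:many} and~\eqref{eq:few} give
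\[
2^\beta\le2\ell(\ell+1)k^\ell\le(2k)^\ell\le2^{k\ell},
\]
that is, $\beta\le k\ell$.

For a word $z\in\Sigma_k^\ell$, we apply this bound to the first slow phase $i$ such that $z_i=z$, if there is one.
It shows that at most $k\ell$ slow phases $j$ satisfy $z_j=z$.
So there are at most $k^\ell\cdot k\ell=t/2$ slow phases, as announced.

If phase $i$ is not slow, then it uses more than $\frac{N}{2m_i}(\ell+1)m_i>\ell N/2$ letters.
Thus the number of letters used is greater than
\[
\frac t2\cdot\frac{\ell N}2=2K(\rho+1)tN=2KS\ge|u|,
\]
which is impossible.
\end{proof}

\begin{lemma}\label{lem:closed}
Every word $w$ of length $2KS$ over $\Sigma_k$ has a non-empty factor $u$ with the following property.
If $0\le\tau\le t$ and $x$ has type $\tau$ in $u$, then $u$ has a factor $xvx$ such that $v$ matches $T_\tau$ in $u$.
\end{lemma}

\begin{proof}
For $\tau\ge1$, the property holds for every $u$, by the definition of types and~\eqref{eq:zero}. So we only have to consider $\tau=0$.

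Let $e\ge0$ be the least integer such that $w$ has a factor $u$ of length $3^e\cdot2S$ with at most $e$ distinct factors of type $0$.
There are $q$ non-empty words of length at most $\rho$ over $\Sigma_k$, and $|w|=3^q\cdot2S$. So $e$ exists and $e\le q$.
Moreover $e\ge1$, since every letter of $u$ has type $0$.
Write $u=u_1u_2u_3$ with $|u_1|=|u_2|=|u_3|$.
By the minimality of $e$, both $u_1$ and $u_3$ have at least $e$ distinct factors of type $0$.
So both contain every factor $x$ of type $0$ in $u$.
This gives a factor $xvx$ of $u$ such that $v$ contains $u_2$, and thus $2S\le|v|\le2KS$.
By Lemma~\ref{lem:cut}, $v$ matches $T_0$ in $v$, and hence in $u$.
\end{proof}

The words $T_\tau$ do not depend on $w$. This allows us to take a product over all the words $w$, as one does for homomorphisms of directed graphs.
Such homomorphisms were used in~\cite{nice} for formulas with fragments of the form $XYX$.

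\begin{proof}[Proof of Theorem~\ref{thm:large}]
Let $\mathcal W=\Sigma_k^{2KS}$. For each $w\in\mathcal W$, we fix a factor $u_w$ given by Lemma~\ref{lem:closed}.
The variables of $f$ are all the pairs
\[
X=\bigl(\tau,(x_w)_{w\in\mathcal W}\bigr)
\]
such that $0\le\tau\le t$ and $x_w$ has type $\tau$ in $u_w$ for every $w\in\mathcal W$.
This set is finite, and it is non-empty since letters have type $0$.
For each $w$, we define a non-erasing morphism $h_w$ by $h_w(X)=x_w$.

Let $X$ be a variable as above and write $T_\tau=\tau_1\cdots\tau_m$.
For each $w$, we use Lemma~\ref{lem:closed} to choose a factor $x_wy_{w,1}\cdots y_{w,m}x_w$ of $u_w$ such that $y_{w,j}$ has type $\tau_j$ in $u_w$ for every $j$.
Then $Y_j=\bigl(\tau_j,(y_{w,j})_{w\in\mathcal W}\bigr)$ is a variable, and we put
\[
\phi_X=XY_1\cdots Y_mX.
\]
The fragments of $f$ are the words $\phi_X$.
The formula is nice because $X$ appears at least twice in $\phi_X$.
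For all $w$ and $X$, the word $h_w(\phi_X)=x_wy_{w,1}\cdots y_{w,m}x_w$ is a factor of $w$.
So $h_w$ is an occurrence of $f$ in $w$.
Thus no word of length $2KS$ over $\Sigma_k$ avoids $f$, and $\lambda(f)>k$.
\end{proof}

Recall that $\lambda(f)$ is finite because $f$ is nice~\cite{nice}. This also follows from Section~\ref{sec:upper}.

\section{Nice formulas with prescribed index}\label{sec:exact}

\begin{theorem}\label{thm:exact}
For every integer $k\ge2$, there exists a nice formula with index exactly $k$.
\end{theorem}

We turn a formula of very large index into a sequence of formulas whose index goes down to $2$, and we show that the value we want is not skipped.

Let $f$ be a nice formula. We introduce two symbols $X^-$ and $X^+$ for each variable $X$ of $f$.
Consider the equivalence relation generated by $X^+\sim Y^-$ whenever $XY$ is a factor of a fragment, and denote classes by square brackets.
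The classes are the components of the adjacency graph of $f$, a classical tool in the study of unavoidable patterns, see~\cite{BMT,Cassaigne}.
Let $r\ge1$. For each class $C$, let $Z_C$ be a word made of $r$ distinct new variables, where different classes use different variables.
The formula $f^{[r]}$ is obtained by replacing every fragment $X_1X_2\cdots X_m$ of $f$ by
\[
Z_{[X_1^-]}\,X_1\,Z_{[X_1^+]}\,X_2\,Z_{[X_2^+]}\cdots X_m\,Z_{[X_m^+]}.
\]
Since $[X_j^+]=[X_{j+1}^-]$, each copy of a variable $X$ of $f$ is preceded by $Z_{[X^-]}$ and followed by $Z_{[X^+]}$.
In particular, $f^{[r]}$ is nice.
To specify an occurrence of $f^{[r]}$, it is enough to give a non-empty image to each variable of $f$ and an image of length at least $r$ to each $Z_C$.

\begin{lemma}\label{lem:root}
If $f^{[r]}$ is $k$-avoidable, then $f$ is $k^{2r+1}$-avoidable.
\end{lemma}

\begin{proof}
Let $w$ be an infinite word over $\Sigma_k$ avoiding $f^{[r]}$.
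Write $w=z_0a_0z_1a_1\cdots$ with $|z_j|=r$ and $|a_j|=1$.
Let $w'$ be the infinite word whose $j$-th letter is the triple $(z_j,a_j,z_{j+1})$. Its alphabet has size at most $k^{2r+1}$.

Suppose that $h$ is an occurrence of $f$ in $w'$, and let $X$ be a variable.
The word $h(X)$ has the form $(z_i,a_i,z_{i+1})\cdots(z_j,a_j,z_{j+1})$.
So it determines the words $z(X^-)=z_i$, $z(X^+)=z_{j+1}$, and $y_X=a_iz_{i+1}\cdots z_ja_j$, where $y_X=a_i$ if $i=j$.
If $XY$ is a factor of a fragment, then $h(XY)$ is a factor of $w'$, and thus $z(X^+)=z(Y^-)$.
So $z$ takes a single value $z(C)$ on each class $C$.
Then $X\mapsto y_X$, $Z_C\mapsto z(C)$ is an occurrence of $f^{[r]}$ in $w$, a contradiction.
\end{proof}

A set $D$ of words of the same length is \emph{comma-free} if a word of $D$ can appear in a product of two words of $D$ only as a prefix or as a suffix.
The next lemma is a standard synchronization argument.

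\begin{lemma}\label{lem:code}
Let $g:\Sigma_k^s\to\Sigma_{k'}^c$ be an injective map with a comma-free image.
Let $r$ and $r'$ be positive integers such that $s\left(\lfloor r'/c\rfloor-1\right)\ge r$.
If $f^{[r]}$ is $k$-avoidable, then $f^{[r']}$ is $k'$-avoidable.
\end{lemma}

\begin{proof}
Let $w=w_0w_1\cdots$ be an infinite word avoiding $f^{[r]}$, where $w_j\in\Sigma_k^s$.
We extend $g$ by concatenation, so that $g(w)=g(w_0)g(w_1)\cdots$, and we call the factors $g(w_j)$ of this factorization the \emph{cells}.
Suppose that $h$ is an occurrence of $f^{[r']}$ in $g(w)$.

For each class $C$, choose a place where $h(Z_C)$ appears in $g(w)$.
Write $h(Z_C)=\alpha_Cg(z_C)\beta_C$, where $g(z_C)$ is the product of the cells that lie entirely in it.
There are at least $\lfloor r'/c\rfloor-1\ge1$ such cells, so $|z_C|\ge r$.
Since the image of $g$ is comma-free, $g(z_C)$ is a product of consecutive cells wherever it appears in $g(w)$.

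Let $X$ be a variable of $f$. As $h(Z_{[X^-]}XZ_{[X^+]})$ is a factor of $g(w)$, we have
\[
\beta_{[X^-]}\,h(X)\,\alpha_{[X^+]}=g(y_X)
\]
for a unique non-empty word $y_X$.
For a fragment $X_1\cdots X_m$ of $f$, the $h$-image of the corresponding fragment of $f^{[r']}$ is
\[
\alpha_{[X_1^-]}\;g\bigl(z_{[X_1^-]}\,y_{X_1}\,z_{[X_1^+]}\cdots y_{X_m}\,z_{[X_m^+]}\bigr)\;\beta_{[X_m^+]},
\]
and its middle part is a product of consecutive cells.
Since $g$ is injective, the argument of $g$ in this expression is a factor of $w$.
So $X\mapsto y_X$, $Z_C\mapsto z_C$ is an occurrence of $f^{[r]}$ in $w$, a contradiction.
\end{proof}

We need some comma-free sets. For $k\ge1$, $a\ge2$, and $n\ge1$, let $D(k,a,n)$ be the set of the words
\[
\texttt{1}^a\,\texttt{0}\,d_1\,\texttt{0}\,d_2\,\texttt{0}\cdots d_n\,\texttt{0}
\qquad\text{with } d_1,\ldots,d_n\in\Sigma_{k+1}^{a-1}.
\]
These $(k+1)^{n(a-1)}$ words have length $na+a+1$.
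In a product of such words, the factor $\texttt{1}^a$ appears only at the beginning of one of them. So $D(k,a,n)$ is comma-free.

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
The formula $AAA$ is nice and has index $2$. So we fix $k\ge2$ and look for a nice formula with index $k+1$.

Choose $a\ge2$ such that $(k+1)^{a-1}\ge k^{a+1}$, and set $n=a+2$ and $c=na+a+1$.
Then $D(k,a,n)$ has at least $k^{n(a+1)}=k^{c+1}$ elements.
So there is an injective map $\Sigma_k^{c+1}\to\Sigma_{k+1}^c$ with a comma-free image.
Let $r_0=c(2c+1)$. If $r\ge r_0$, then $j=\lfloor r/c\rfloor$ satisfies $j\ge2c+1$, so that
\[
(c+1)(j-1)\ge cj+c\ge r+1.
\]
By Lemma~\ref{lem:code}, every nice formula $f$ and every $r\ge r_0$ satisfy
\begin{equation}\label{eq:step}
\lambda\bigl(f^{[r+1]}\bigr)\le k\quad\Longrightarrow\quad\lambda\bigl(f^{[r]}\bigr)\le k+1.
\end{equation}

By Theorem~\ref{thm:large}, there is a nice formula $f$ with $\lambda(f)>k^{2r_0+1}$.
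Lemma~\ref{lem:root} gives $\lambda(f^{[r_0]})>k$.
On the other hand, $f^{[1]}$ is nice, and hence $b$-avoidable for some $b$.
The set $D(1,2,b)$ is a binary comma-free set with $2^b\ge b$ elements.
So Lemma~\ref{lem:code} with $s=1$ shows that $f^{[r]}$ is $2$-avoidable for all large enough $r$.

Thus there is a largest integer $r$ such that $\lambda(f^{[r]})>k$, and $r\ge r_0$.
Then $\lambda(f^{[r+1]})\le k$, and~\eqref{eq:step} gives $\lambda(f^{[r]})=k+1$.
\end{proof}

The infinite word over one letter avoids no formula. So Theorem~\ref{thm:exact} gives all the possible values of the index.

\begin{corollary}
The set of the indices of avoidable patterns is $\{2,3,4,\ldots\}$.
\end{corollary}

\section{An upper bound for nice formulas}\label{sec:upper}

We now show that a nice formula needs very many variables to have a large index.

\begin{theorem}\label{thm:upper}
There is a constant $c$ such that every nice formula $f$ with $n\ge2$ variables satisfies $\lambda(f)\le2\log_2\log_2n+c$.
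\end{theorem}

We use the following result of Beck.

\begin{theorem}[\cite{Beck}]\label{thm:beck}
For every $\varepsilon$ with $0<\varepsilon<1$, there exist an integer $\ell_0$ and an infinite binary word
in which any two disjoint copies of a factor of length $\ell\ge\ell_0$ start at distance at least $(2-\varepsilon)^\ell$.
\end{theorem}

As in~\cite{nice}, a word with few repetitions limits the lengths in an occurrence of a nice formula.
We exclude the remaining occurrences by adding sparse marks that follow the Zimin word~\cite{Zimin}.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $\ell_0$ and $b=b_1b_2\cdots$ be given by Theorem~\ref{thm:beck} with $\varepsilon=\frac12$.
Let $d$ be the least positive integer such that $d\ge\ell_0$ and $4n\ell\le(3/2)^\ell$ for every $\ell\ge d$. Then $d=O(\log n)$.
For each variable $X$, we choose a word $v_X$ starting with $X$ such that $v_XX$ is a factor of a fragment. Let $M=\max_X|v_X|$.

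Let us first show that every occurrence $h$ of $f$ in $b$ satisfies
\begin{equation}\label{eq:short}
|h(v_X)|\le2dM\quad\text{for every variable $X$.}
\end{equation}
Let $L=\max_X|h(v_X)|$ and let $Y$ be a variable such that $\ell=|h(Y)|\ge d$.
The factor $h(v_YY)$ shows that $(3/2)^\ell\le L$.
So the number of copies of $Y$ in any word $v_X$ is at most $1+L(2/3)^\ell\le2L(2/3)^\ell$.
These copies contribute at most $2L\ell(2/3)^\ell\le L/(2n)$ to $|h(v_X)|$.
There are at most $n$ such variables $Y$, and the other variables together contribute at most $dM$.
Hence $L\le L/2+dM$, which gives~\eqref{eq:short}.

Let $s$ be the least integer such that $2^s>2d$.
For every $j\ge1$, we give the letter at position $jM$ of $b$ the \emph{mark} $\min(s,\nu(j))$, where $2^{\nu(j)}$ is the largest power of $2$ dividing $j$.
The other letters get no mark.
We obtain an infinite word $w$ over an alphabet of size $2(s+2)\le2\log_2\log_2n+O(1)$.

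Suppose that $h$ is an occurrence of $f$ in $w$.
Erasing the marks gives an occurrence in $b$, so $h$ satisfies~\eqref{eq:short}.
Some $h(v_X)$ has length at least $M$ and thus contains a marked letter.
Let $e$ be the largest mark that appears in the image of a variable, and let $Y$ be a variable whose image contains it.
The factor $h(v_YY)$ contains two letters with mark $e$ at distance $|h(v_Y)|\le2dM<2^sM$.
The distance between two letters with mark $s$ is a multiple of $2^sM$, so $e<s$.
If the first of our two letters is at position $jM$, then the letter at position $(j+2^e)M$ lies between them and has a mark greater than $e$.
This letter belongs to the image of a variable, contrary to the choice of $e$. So $w$ avoids~$f$.
\end{proof}

Let $n(k)$ be the least number of variables of a nice formula that is not $k$-avoidable.
The formula built in Section~\ref{sec:large} has at most $(t+1)(2KS)^{2k^{2KS}}$ variables.
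Together with Theorem~\ref{thm:upper}, this gives
\[
2^{2^{k/2-O(1)}}\le n(k)\le\exp^{(6)}\bigl(O(k\log k)\bigr),
\]
where $\exp^{(6)}$ is the sixth iterate of the exponential function.
We have not determined the order of growth of $n(k)$.
We also do not know $n(3)$, which is at least $4$ by Theorem~\ref{thm:ternary}.

\end{document}
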